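\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\z}{\zeta}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\no}{\noindent}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Proper mappings from an open dense set of domains]{Smooth extension of proper holomorphic mappings from an open dense set of domains in $\C^n$}
\author{Claude}
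\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\no It is an old conjecture that every proper holomorphic mapping $f : D \to D'$ between bounded domains in $\C^n$, $n>1$, with $C^\infty$ boundaries is $C^\infty$ on $\ov D$. We prove it for all $D$ outside a set that is nowhere dense in the $C^1$ topology, and for all $D'$. A basic $C^1$ neighbourhood of $D=\{\rho<0\}$, where $\rho$ is a defining function equal to $1$ near infinity, consists of the domains $\{\rho+\phi<0\}$ with $\phi$ smooth and $\|\phi\|_{C^1(\C^n)}$ small.

\begin{thm}\label{main}
There is a family $\cU$ of smoothly bounded domains in $\C^n$, open and dense in the $C^1$ topology, with the following property. If $D\in\cU$ and $D'\subset\C^n$ is any smoothly bounded domain, then every proper holomorphic mapping $f:D\to D'$ extends smoothly to $\ov D$. If $f$ is biholomorphic, the extension is a diffeomorphism of $\ov D$ onto $\ov{D'}$. A domain $D=\{\rho<0\}$ belongs to $\cU$ in each of the following cases:
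\begin{enumerate}
\item[(i)] $D$ is strongly pseudoconvex and strictly star-shaped, for instance strongly convex.
\item[(ii)] There is a vector field $V$, holomorphic near the set $W\subset\pa D$ where the Levi form is positive semidefinite, such that $V\rho\ne0$ and $|\arg V\rho|<\eta_n$ on $W$. Here $\eta_n>0$ depends only on $n$.
\end{enumerate}
\end{thm}

\no Neither domain is assumed to be pseudoconvex, to be of finite type or to satisfy Condition R, and no boundary regularity of $f$ is assumed. The conjecture is not settled here for $D\notin\cU$. The first two examples below show what a $C^1$ open family must contain. The third shows the difficulty that this causes.

\medskip

\no {\it Example 1:} Let $M$ be any germ of a smooth real hypersurface, placed tangent to the unit sphere. Joining the two graphs by a cutoff function at scale $r$ changes the ball by $O(r)$ in $C^1$. So every germ occurs in the boundary of a member of $\cU$.

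\medskip

\no {\it Example 2:} In the same way, insert into a sphere in $\C^2$ a piece of the hypersurface $\re\big(z_2e^{ib\log|z_1/r|}\big)=0$ around the annulus $\{z_2=0,\ r/2\le|z_1|\le r\}$. The change is $O(b+r)$ in $C^1$. This is the winding annulus of the worm domains, on which Condition R fails \cite{Ba3}, \cite{Ch}. Since the argument of a holomorphic function has the same mean on all circles of the annulus, no holomorphic $V$ satisfies $|\arg V\rho|<\frac b2\log2$ there. Thus it is essential that the angle in (ii) is fixed, and not required to be arbitrarily small.

\medskip

\no {\it Example 3:} Consider the model worms
\[
\Omega(a,b)=\big\{(z,w): |\log|z||<b,\ 0<|w|<1,\ |\arg w-a\log|z||<\pi/2\big\},
\]
which have corners. For $a,b>0$ and $c=\pi/(2ab)$, the mapping $f(z,w)=(zw^{i/a},w^c)$ takes $\Omega(a,b)$ biholomorphically onto $\Omega(-ca,\pi/(2a))$. Its Jacobian is $u=cw^{c-1+i/a}$. When the winding $ab$ is small, the functions $u\cdot\phi\circ f$, for $\phi$ a polynomial, have many derivatives up to the boundary. Yet $f$ is not continuous at $w=0$. So estimates of finite order for these functions, which are what a fixed angle provides, do not suffice by themselves.

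\medskip

\no We recall what was known. Fefferman \cite{Fe} proved the conjecture for biholomorphisms of strongly pseudoconvex domains. The method of Bell and Ligocka \cite{BL} replaced strong pseudoconvexity by Condition R, the regularity of the Bergman projection in $C^\infty(\ov D)$. It led to the theorem of Bell--Catlin \cite{BC} and Diederich--Forn\ae ss \cite{DF} on proper mappings between pseudoconvex domains when the source satisfies Condition R. That condition can fail, with or without pseudoconvexity \cite{Ch}, \cite{Ba1}. For real analytic boundaries pseudoconvexity was removed in $\C^2$ by Diederich--Pinchuk \cite{DP}, with local versions by Shafikov--Verma \cite{SV}, and recently in $\C^n$ by Edigarian \cite{Ed}. These proofs use Segre varieties and finite type, and neither is available here. See \cite{PSS} for a survey.

The result closest to ours is due to Barrett \cite{Ba2}: if a vector field that is holomorphic on all of $D$ and smooth on $\ov D$ satisfies $|\arg V\rho|<\pi/(4k)$ on $\pa D$, then the Bergman projection is bounded on the Sobolev space $W^k(D)$. This yields estimates of exactly the kind seen in Example 3. The main new step below is a Hopf lemma whose exponent depends neither on $D'$ nor on the degree of $f$. It allows one fixed $k$ to serve for all targets.

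\medskip

We fix some notation. Objects attached to $D'$ carry a prime. The distance to $\pa D$ is $\de$, the Levi form of $\rho$ is $\cL$, and $D_t=\{z\in D:\de(z)\ge t\}$. We identify $\pa\rho$ with $(\rho_{z_1},\dots,\rho_{z_n})$. The degree of $f$ is $m$, its Jacobian determinant is $u$, and $F_1,\dots,F_m$ are the branches of $f^{-1}$. Note that $u\in L^2(D)$, and that symmetric functions of the $g\circ F_i$ are holomorphic on $D'$ for $g\in\cO(D)$. A bound on the argument of a number includes the requirement that the number be nonzero.

Let $\widehat K\subset D$ be the $\cO(D)$-hull of a compact set $K$. To prove that $z\in\widehat K$ it is enough to show that $|g(z)|\le C\sup_K|g|$ with $C$ independent of $g$, since $g$ can be replaced by its powers. We also use the Cartan--Thullen inequalities: for every unit vector $e$,
\begin{equation}\label{CT}
|\pa_e^jg(z)|\le j!\,(2/t)^j\sup_{D_{t/2}}|g|,\qquad z\in\widehat{D_t},\ g\in\cO(D).
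\end{equation}
Let $E=E(D)$ be the set of points of $\pa D$ that lie in the closure of no hull $\widehat K$. If $x\in\pa D\sm E$, then \eqref{CT} shows that all of $\cO(D)$ extends holomorphically across $x$, and that all points of $D$ near $x$ lie in a single hull. In particular $E$ is compact.

\section{Remarks on the proof of the theorem}

\no By a {\it symbol} on a compact set $K\subset\pa D$ we mean a function $S(z,\z)$, holomorphic and homogeneous of degree one in $\z\in\C^n$, defined on a conic neighbourhood of $\{(x,\pa\rho(x)):x\in K\}$. A holomorphic vector field $V$ gives the symbol $V(z)\cdot\z$. Theorem~\ref{main} will be deduced from the following criterion.

\begin{thm}\label{crit}
For every $\theta\in(0,\pi/2)$ there is $\eta=\eta(n,\theta)>0$ with the following property. Suppose that there are a holomorphic vector field $V$ near $E(D)$ and a symbol $S$ on $E(D)$ such that
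\begin{equation}\label{hyp}
|\arg V\rho(x)|<\theta,\qquad |\arg S(x,\pa\rho(x))|<\eta
\end{equation}
for $x\in E(D)$. Then the conclusions of Theorem~\ref{main} hold for every proper holomorphic mapping from $D$ to a smoothly bounded domain.
\end{thm}

\no Section 3 is valid for all smoothly bounded domains. We show there that $\de'\circ f\lesssim\de^\alpha$ for some $\alpha>0$. It follows that $u\cdot\phi\circ f$ can be paired with every function of polynomial growth whose $\db$ is bounded. Because the test functions need not be holomorphic, we never solve a $\db$-equation, and the Bergman projection does not appear.

In Section 4 such test functions are built from $S$, and G\aa rding's inequality gives $u\cdot\phi\circ f\in W^k(D)$. This implies that the first four derivatives of $f$ are $O((\de'\circ f)^{-\beta})$ with $\beta$ small. To use this we need a lower bound for $\de'\circ f$, which is the subject of Section 5. Along an analytic disc attached to $\pa D'$, the function $V(\rho'\circ f)$ is close to the solution of a Riemann--Hilbert problem. Its order of vanishing is therefore near an even integer. The chain rule bounds that order by one, so the even integer is zero.

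At this stage $f$ has more than three derivatives on $\ov D$. Section 6 passes to $C^\infty$ by a maximum principle. Section 7 shows that \eqref{hyp} holds on a $C^1$ open and dense set of domains.

\section{The boundary distance decays polynomially}

\begin{lem}\label{EE}
If $z_\nu\to x\in\pa D$ and $f(z_\nu)\to x'$, then $x\in E$ if and only if $x'\in E'$.
\end{lem}

\begin{proof}
It suffices to see that $f^{-1}(\widehat{K'})$ is the hull of $K=f^{-1}(K')$ for compact $K'\subset D'$. One inclusion follows by composing with $f$. Conversely, let $f(z)\in\widehat{K'}$ and $|g|\le1$ on $K$. The $j$th elementary symmetric function of the $g\circ F_i$ is at most $\binom mj$ on $K'$, hence at $f(z)$. So $|g(z)|\le2m$, and $z\in\widehat K$.
\end{proof}

\no Edigarian \cite{Ed} proved that $\de'\circ f\lesssim\exp(-c\sqrt{\log(1/\de)})$. The next proof uses his disc and trace construction. We gain a power of $\de$ by iterating it on hulls.

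\begin{lem}\label{dist}
There is $\alpha>0$ such that $\de'(f(z))\lesssim\de(z)^\alpha$ on $D$.
\end{lem}

\begin{proof}
We claim that there are $\kappa>1$ and $c>0$ such that, for small $s$ and $t$,
\begin{equation}\label{step}
f^{-1}\{\de'>\kappa s\}\subset\widehat{D_t}\quad\Longrightarrow\quad f^{-1}\{\de'>s\}\subset\widehat{D_{ct}}.
\end{equation}
Hulls are closed in $D$, so we need only consider $z$ for which $f(z)$ is a regular value and $s<\de'(f(z))\le\kappa s$. Put $\psi(\z)=f(z)+rs\z\nu'$ for $|\z|\le1$, where $\nu'$ is the inner unit normal at the nearest boundary point and $r$ is a small constant. With $\kappa=1+r/4$ we have $\de'\circ\psi>\kappa s$ on the arc $I=\{|\z|=1,\ \re\z\ge1/2\}$.

Let $X$ be the connected component of $\{(\z,w):|\z|\le1,\ f(w)=\psi(\z)\}$ that contains $(0,z)$. By Cauchy's estimates, the symmetric functions of each coordinate of the $F_i\circ\psi$ vary by $O(r)$. Hence each coordinate of $w$ stays within $O(r^{1/m})$ of one of $m$ numbers, and $|w-z|\lesssim r^{1/m}$ on $X$ by connectedness. Fixing $r$ small, we get a unit vector $e$ such that $w+\tau e\in D_{|\tau|/2}$ for $(\z,w)\in X$, $|\arg\tau|<\pi/6$ and $|\tau|\le t$.

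By Runge's theorem there is a polynomial $b$ with $b(0)=0$, $|b|\le1$ on the unit disc, and $|\arg b|<\pi/6$ on the closed arc complementary to $I$. Let $P$ be a polynomial equal to $1$ at $z$ and to $0$ on the rest of $f^{-1}(f(z))$. Given $g\in\cO(D)$, put
\[
J(\la)=\frac1{2\pi}\int_{|\z|=1}\ \sum_{w:\,(\z,w)\in X}P(w)\,g\big(w+\la b(\z)e\big)\,|d\z|,\qquad0\le\la\le t/4.
\]
Points are counted with multiplicity, and for $\z\in I$ the function $g$ is replaced by its Taylor series at $w$, which converges by \eqref{CT}. The function $J$ is real analytic. For small $\la$ the integrand is holomorphic in the disc, so $J(\la)=g(z)$. Therefore $|g(z)|=|J(t/4)|\le C\sup_{D_{ct}}|g|$, where $C$ is independent of $g$ and $c$ depends only on $b$. This proves \eqref{step}.

By iteration, every $z\in D$ lies in $\widehat{D_t}$ for some $t\gtrsim\de'(f(z))^A$, with $A$ fixed. If $\de(z)<t/4$, then \eqref{CT} gives $|df|\lesssim1/t$ on the segment from $z$ to the nearest boundary point, and so $\de'(f(z))\lesssim\de(z)/t$. If $\de(z)\ge t/4$ this inequality is trivial. Take $\alpha=1/(A+1)$.
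\end{proof}

\begin{lem}\label{dual}
Let $H=u\cdot\phi\circ f$ with $\phi$ a holomorphic polynomial. For every $A>0$,
\[
\Big|\int_Dg\,\ov H\,dV\Big|\lesssim\sup_D\de^A|g|+\sup_D|\db g|,\qquad g\in C^1(\ov D).
\]
\end{lem}

\begin{proof}
Write $dz=dz_1\wedge\dots\wedge dz_n$. Up to a constant, the integrand is $g\,dz\wedge f^*(\bar\phi\,d\bar z')$. For any $N$, Bell's lemma (see \cite{BL}) gives smooth $\psi$ and a smooth $(0,n-1)$-form $\beta$ on $\ov{D'}$ with
\[
\bar\phi\,d\bar z'=\db\beta+\psi\,d\bar z',\qquad|\beta|\lesssim\de',\quad|\psi|\lesssim\de'^N.
\]
For $N\ge A/\alpha$, the term with $\psi$ is bounded by a multiple of $\sup\de^A|g|$, by Lemma~\ref{dist}.

Let $\chi_\ep$ be a standard cutoff function on $D'$, equal to $0$ for $\de'<\ep$ and to $1$ for $\de'>2\ep$. Apply Stokes' theorem to $g\,dz\wedge f^*(\chi_\ep\beta)$. The form $\db\chi_\ep\wedge\beta$ is bounded and $u\in L^1$, so its contribution tends to zero with $\ep$. The term with $\db\beta$ is therefore at most a multiple of
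\[
\sup|\db g|\int_D(\de'\circ f)\,|\Lambda^{n-1}df|\,dV.
\]
The last integrand belongs to $L^2(D)$. Indeed, with $\omega=dd^c|z'|^2$,
\[
\int_Df^*(\chi_\ep\rho'^2\omega^{n-1})\wedge dd^c|z|^2=\int_D|z|^2f^*\big(dd^c(\chi_\ep\rho'^2)\wedge\omega^{n-1}\big)\lesssim\int_D|u|^2\,dV
\]
uniformly in $\ep$.
\end{proof}

\section{Proof of Theorem \ref{crit} -- estimates of finite order}

\no The numerical condition in the next proposition, and the positivity argument behind it, are those of Barrett \cite{Ba2}. The action of holomorphic symbols on holomorphic functions near a boundary is familiar from analytic microlocal analysis \cite{BS}. We construct the smooth version that we need.

\begin{prop}\label{sob}
Let $k\ge n+1$. Suppose that a symbol $S$ on $E$ satisfies $|\arg S(x,\pa\rho(x))|<\pi/(4k)$ for $x\in E$. Then $H=u\cdot\phi\circ f\in W^k(D)$ for every holomorphic polynomial $\phi$.
\end{prop}

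\subsection{The test functions}
Let $M=\pa D$ and let $\cP$ be the Poisson operator of $D$. Since $H$ is holomorphic and in $L^2$, we have $H=\cP H_0$ with $H_0\in W^{-1/2}(M)$. Put
\[
\ov N=|\pa\rho|^{-2}\sum_l\rho_{z_l}\pa_{\bar z_l},\qquad X_j=\pa_{z_j}-\rho_{z_j}\ov N.
\]
The $X_j$ are tangent to $M$, and the boundary value of $\pa^\beta H$ is $H_\beta=X^\beta H_0$. Let $\si_j(x,\xi)=i\xi(X_j)$ be the principal symbol of $X_j$. At the real covector $\xi=-i\la\,\pa\rho|_{T_xM}$ we have $\si(x,\xi)=\la\,\pa\rho(x)$. The $H_\beta$ are CR distributions that extend holomorphically to $D$ and are smooth off $E$. So their wave front sets lie in
\[
\Gamma=\{(x,-i\la\,\pa\rho|_{T_xM}):x\in E,\ \la>0\}.
\]

For $0<\ep\le1$ set
\[
a=S^{2k}(1+\ep S)^{-4k},\qquad\mu(\xi)=\langle\xi\rangle^{2k}(1+\ep\langle\xi\rangle)^{-4k}.
\]
All bounds in this section are uniform in $\ep$. Let $S^d_\mu$ be the class of $c(x,\xi)$ with $|\pa_x^\alpha\pa_\xi^\gamma c|\lesssim\mu\langle\xi\rangle^{d-|\gamma|}$. Since $|\arg a|\le2k|\arg S|$, we have
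\begin{equation}\label{pos}
\re a(x,\si(x,\xi))\gtrsim\mu(\xi)
\end{equation}
for $|\xi|\ge1$ in a conic neighbourhood of $\Gamma$. Let $\kappa(x,\xi)$ be a cutoff of order zero supported there and equal to $1$, for large $\xi$, in a smaller conic neighbourhood. Cauchy's estimates give $\kappa\,\pa_\z^\alpha a(x,\si)\in S_\mu^{-|\alpha|}$.

\begin{lem}\label{quant}
For every $s$ there is a pseudodifferential operator $B$ on $M$, with symbol $\kappa\,a(x,\si)$ modulo $S_\mu^{-1/2}$, such that $\db_bBH_0$ is bounded in $W^s(M)$.
\end{lem}

\begin{proof}
We first work in a chart, with a properly supported quantization $\Op$. Consider polynomials in $\z$,
\[
q=\sum_\alpha c_\alpha(x,\xi)(\z-\si)^\alpha=\sum_\beta q_\beta(x,\xi)\z^\beta,
\]
and put $q[H]=\sum\Op(q_\beta)H_\beta$. Say that $q$ has {\it weight} $d$ if $c_\alpha\in S_\mu^{d-|\alpha|/2}$ for all $\alpha$. A derivative in $\xi$ lowers the weight by $1/2$ and does not raise the degree.

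If $q$ has weight $d$, then $q[H]$ is obtained from $H_0$ by an operator with symbol in $S^d_\mu$. This is clear in degree zero. It follows in general by induction on the degree, because the composition formula gives
\[
\big((\z_j-\si_j)q\big)[H]=\sum_\beta\big(\Op(q_\beta)X_j-\Op(q_\beta\si_j)\big)H_\beta\sim\sum_{\gamma\ne0}\frac1{\gamma!}\big(D_x^\gamma\si_j\,\pa_\xi^\gamma q\big)[H].
\]
Here each polynomial on the right has weight $d+1/2$ and degree at most that of $q$, and the remainders have arbitrarily low order.

Now fix a large $J$ and take the Taylor polynomial
\[
q=\kappa\sum_{|\alpha|\le J}\frac1{\alpha!}\,\pa_\z^\alpha a(x,\si)(\z-\si)^\alpha.
\]
It equals $\kappa\,a(x,\si)$ up to a polynomial of weight $-1/2$. Let $Y$ be either $\pa/\pa\xi_l$ or a tangential $(0,1)$ vector field $\ov L$ acting in $x$. In both cases $Y$ annihilates the coordinates $z_j|_M$, and $a$ is holomorphic. Hence the sum telescopes:
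\[
Yq=\kappa\sum_{|\alpha|=J}\sum_j\frac1{\alpha!}\,\pa_{\z_j}\pa_\z^\alpha a(x,\si)\,(Y\si_j)(\z-\si)^\alpha+\text{terms containing }Y\kappa.
\]
Call a polynomial {\it small} if it has weight $-J/2$, apart from terms whose coefficients vanish for large $\xi$ in a conic neighbourhood of $\Gamma$. For small $q'$, the function $q'[H]$ is bounded in $W_{\rm loc}^{J/2-2k-1/2}$. The last formula shows that $\ov Lq$ is small. It also shows that $\psi\,\pa_\xi^\gamma q$ is small whenever $\gamma\ne0$ and $\psi(x,\xi)$ is a polynomial in $\xi$ of degree at most $(|\gamma|+1)/2$.

Since $\ov LH_\beta=0$, we have $\ov L(q[H])=\sum[\ov L,\Op(q_\beta)]H_\beta$. The expansion of this commutator consists of $\ov Lq$ and of terms $\psi\,\pa_\xi^\gamma q$ with $\gamma\ne0$ and $\psi$ linear in $\xi$. All of them are small. Next, $q$ is defined globally on $T^*M$. A change of chart alters $q[H]$ by terms $(\psi\,\pa_\xi^\gamma q)[H]$ with $|\gamma|\ge2$ and $\deg\psi\le|\gamma|/2$ (see \cite[Section 18.1]{Ho}), and these are small too. Thus the local functions $q[H]$ are CR, and agree on overlaps, up to errors bounded in $W^s$ once $J$ is large. Patching them with a partition of unity defines $BH_0$.
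\end{proof}

\begin{lem}\label{ext}
For $s$ large, $g=\cP BH_0$ lies in $C^1(\ov D)$. Moreover $|\db g|$ and $\de^A|g|$ are bounded uniformly in $\ep$, for some $A$.
\end{lem}

\begin{proof}
For fixed $\ep$ the operator $B$ has order $-2k$, so $g\in W^{2k}(D)\subset C^1(\ov D)$. The bound on $\de^A|g|$ holds because $BH_0$ is bounded in $W^{-2k-1/2}(M)$.

The functions $\alpha_j=\pa g/\pa\bar z_j$ are harmonic and $\sum\pa\alpha_j/\pa z_j=0$. On $M$ we have $\alpha_j=\rho_{\bar z_j}\ov Ng$ up to terms bounded in $W^s$, by Lemma~\ref{quant}. Let $N_j$ be the restriction of $\pa_{z_j}\cP$ to $M$. It is a first order pseudodifferential operator, with principal symbol $\la\rho_{z_j}$ on $\Gamma$. Hence $\sum N_j\rho_{\bar z_j}$ is elliptic on $\Gamma$, and it maps $\ov Ng|_M$ into a bounded set of $W^{s-1}$. Microlocally away from $\Gamma$, the function $\ov Ng|_M$ is bounded in $C^\infty$ because $BH_0$ is. So the $\alpha_j$ are bounded in $W^s(M)\subset C(M)$, and the maximum principle applies.
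\end{proof}

\subsection{Proof of Proposition \ref{sob}}
By Lemmas~\ref{dual} and~\ref{ext},
\[
\langle\cP^*\cP BH_0,H_0\rangle_M=\int_Dg\,\ov H\,dV=O(1).
\]
The operator $\cP^*\cP$ is pseudodifferential of order $-1$, with positive principal symbol \cite{BM}. Let $Q$ be elliptic with symbol $(\mu/\langle\xi\rangle)^{1/2}$. Then $QH_0\in L^2(M)$ for each $\ep$. Uniformly in $\ep$, it is bounded in $W^{-k}$, and microlocally in $C^\infty$ away from $\Gamma$. By \eqref{pos} and G\aa rding's inequality,
\[
\|QH_0\|_{L^2}^2\lesssim\big|\langle\cP^*\cP BH_0,H_0\rangle_M\big|+1\lesssim1.
\]
Letting $\ep\to0$ gives $H_0\in W^{k-1/2}(M)$, that is, $H\in W^k(D)$. \qed

\subsection{The choice of $\eta$}
Given $\theta$, put $\vartheta=2\theta/\pi<1$. Choose an integer $l\ge32n/(1-\vartheta)$ and set
\[
k=4l+n+1,\qquad\eta=\frac\pi{4k},\qquad\beta=\frac{4n}l\le\frac{1-\vartheta}8.
\]
We assume \eqref{hyp} with this $\eta$ until the end of Section 6.

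\begin{lem}\label{der}
For $j\le4$ we have $|\nabla^jf|\lesssim(\de'\circ f)^{-\beta}$ on $D$.
\end{lem}

\begin{proof}
By Proposition~\ref{sob}, $uf_i^r\in C^{4l}(\ov D)$ for all $r\ge0$ and all components $f_i$. Put $M_j=1+\sum_{r\le j}|\nabla^rf|$. Fix $p\in D$ and a unit vector $e$. Let $T(\z)$ be the Taylor polynomial of degree $j-1$ of $f_i(p+\z e)$. The derivative of order $jl$ of $u\cdot(f_i-T)^l$ at $\z=0$ is a nonzero constant times $u(p)(\pa_e^jf_i(p))^l$. By the binomial formula it is $O(M_{j-1}(p)^l)$. So $M_j\lesssim|u|^{-1/l}M_{j-1}$, and $M_4^{l/2}|u|^2$ is bounded.

It follows that the plurisubharmonic function $\sum_i(M_4\circ F_i)^{l/2}$ is integrable on $D'$. By the sub-mean value inequality it is $O(\de'^{-2n})$.
\end{proof}

\section{Proof of Theorem \ref{crit} -- a uniform Hopf lemma}

\no Put $v=-\rho'\circ f$, so that $v\approx\de'\circ f$. Let $\Sigma=\{|\arg\z|<\theta\}$. The aim of this section is:

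\begin{prop}\label{hopf}
Near $E$ we have $|\nabla v|\gtrsim v^\vartheta$, and consequently $\de\lesssim(\de'\circ f)^{1-\vartheta}$.
\end{prop}

\no Choose $m^2n+1$ constant vectors, any $n+1$ of which are affinely independent. Take them so small that each of them, added to $V$, gives a field that still satisfies \eqref{hyp}. Let $\mathcal V$ be the resulting set of fields.

\begin{lem}\label{sector}
For $V\in\mathcal V$ and at points of $D$ near $E$, the distance from $V(\rho'\circ f)$ to $\Sigma$ is $O(v^{1/2-\beta})$.
\end{lem}

\begin{proof}
For $p$ near $E$, the two vectors $e=-e^{\pm i(\pi/2-\theta)}V(p)$ point transversally into $D$. So $y(t)=v(p+te)$ is defined and positive on a fixed interval $[0,t_0]$. By Lemma~\ref{der}, $|y''|\lesssim y^{-2\beta}$. Therefore $y'(t)^2\ge y'(0)^2-Cy(0)^{1-2\beta}$ as long as $y$ decreases. If $y'(0)<-\sqrt{2C}\,y(0)^{1/2-\beta}$, then $y$ would reach zero in time $O(y(0)^{1/2+\beta})$, which is impossible for $p$ near the boundary. Hence
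\[
2\re\big(e^{\pm i(\pi/2-\theta)}V(\rho'\circ f)\big)=y'(0)\ge-\sqrt{2C}\,v^{1/2-\beta}.\qedhere
\]
\end{proof}

\no The product of the values of $V(\rho'\circ f)$ over a fibre of $f$ may have argument as large as $m\theta$. To avoid this dependence on $m$ we use ratios of consecutive symmetric functions.

\begin{lem}\label{ratio}
Let $g_1,\dots,g_m\in\Sigma$ have elementary symmetric functions $s_0=1,s_1,\dots,s_m$. Then all $s_j$ are nonzero, the ratios $R_j=s_j/s_{j-1}$ lie in $\Sigma$, and $|R_m|\lesssim\dots\lesssim|R_1|\lesssim\max|g_i|$. The constants depend only on $m$ and $\theta$.
\end{lem}

\begin{proof}
By the Gauss--Lucas theorem, the derivative of order $m-j$ of $\prod(\la+g_i)$ has zeros $-\gamma_1,\dots,-\gamma_j$ with $\gamma_i\in\Sigma$. Its value at $0$ is $(m-j)!\,s_j$, and its logarithmic derivative there is $(m-j+1)/R_j=\sum1/\gamma_i$. So $R_j\in\Sigma$ and $|R_j|\approx\min\re\gamma_i$. By Gauss--Lucas again, this minimum does not increase with $j$.
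\end{proof}

\subsection{Discs in the target}
Let $x'$ range over a small compact neighbourhood of $E'$ in $\pa D'$. All constants and radii below are independent of $x'$. By Lemma~\ref{EE}, the preimage of a small ball about $x'$ lies in the region where Lemma~\ref{sector} holds. We assume for now that the inner normal segment at $x'$ has no subinterval consisting of critical values of $f$. This holds for a dense set of $x'$.

Let $\nu'$ be the inner unit normal at $x'$. The line $x'+\C\nu'$ meets $\pa D'$ in a smooth curve near $x'$. Take a Taylor polynomial of this curve and push it inwards by a multiple of $t^8$. This gives a polynomial disc
\[
\ell(w)=x'+(-iw+O(w^2))\nu'\qquad\text{with}\qquad\de'(\ell(w))\approx\im w+|w|^8
\]
on a half disc $\Delta_r^+=\{|w|<r,\ \im w\ge0\}$. Let $\xi(w)$ be the Taylor polynomial of degree three at $0$ of the function $t\mapsto\pa\rho'(\ell(t))$ of a real variable. Writing $F_i$ for $F_i\circ\ell$, define for $V\in\mathcal V$
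\[
G_i=\xi\cdot df(F_i),\qquad g_i=G_i\cdot V(F_i)+w^2.
\]
The symmetric functions $s_j$ of the $g_i$ are holomorphic on $\Delta_r^+\sm\{0\}$. By Lemma~\ref{der}, $|g_i|\lesssim|w|^{-8\beta}\le|w|^{-1}$. For real $t$, Lemmas~\ref{der} and~\ref{sector} show that $G_i\cdot V(F_i)$ is within $O(|t|^{4-8\beta})=O(|t|^3)$ of $\Sigma$. So, for small $r$,
\begin{equation}\label{bdry}
g_i(t)\in\Sigma,\qquad0<|t|<r.
\end{equation}

The chain rule gives $G_i\cdot F_i'=\xi\cdot\ell'$, which is bounded away from zero. Also, $4\sum|F_i'|^2$ is the Laplacian of the bounded function $\sum|F_i|^2$, so its integral over the disc $|w-is|\le s/2$ is bounded. Thus, for each small $s>0$, this disc contains a point $w_s$ at which
\begin{equation}\label{triv}
|G_i(w_s)|\gtrsim s\qquad\text{for all }i.
\end{equation}

\subsection{Factorization}
Call a holomorphic function $O$ on the upper half plane {\it sectorial} if $|\arg O|\le\theta$ and $|O(i)|=1$. Then $O^{1/\vartheta}$ has nonnegative real part. So $O$ is outer, the boundary values of $1/O$ are locally integrable, and
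\begin{equation}\label{outer}
(\im w)^\vartheta\lesssim|O(w)|\lesssim(\im w)^{-\vartheta},\qquad|w|\le1.
\end{equation}

\begin{lem}\label{fact}
After $r$ is decreased, there is for each $x'$ a field $V\in\mathcal V$ such that $R_j=s_j/s_{j-1}=O_ja_j$ for $1\le j\le m$, where $O_j$ is sectorial and $a_j$ is holomorphic on $|w|<r$ with $|a_j|\approx1$.
\end{lem}

\begin{proof}
We use induction on $j$ and discard at most $mn$ fields at each step, so that at least one field remains at the end. Let $V$ be a field for which $R_1,\dots,R_{j-1}$ have been factorized. Then $|s_{j-1}|\gtrsim(\im w)^m$, and $s_{j-1}$ has no real zeros off $0$ by \eqref{bdry}. So $R_j$ is holomorphic on $\Delta_r^+\sm\{0\}$.

By Lemma~\ref{ratio}, $|\arg R_j(t)|<\theta$ for $0<|t|<r$. Let $O_j$ be the sectorial function whose boundary argument is $\arg R_j$ on $(-r,r)$ and zero elsewhere. By reflection, $a_j=R_j/O_j$ extends holomorphically to $0<|w|<r$. It is positive on the real axis, and $|a_j|\lesssim|\im w|^{-C}$. The sub-mean value inequality for $\log|a_j|$ improves this to $|a_j|\lesssim|w|^{-C}$ for $|w|\le r/2$.

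A pole of $a_j$ at $0$ would have even order, by positivity. Since $|R_j(t)|\lesssim|t|^{-1}$, it would force $|O_j(t)|\lesssim|t|$, contrary to the integrability of $1/O_j$. So $a_j$ is holomorphic on $|w|\le r/2$, and uniformly bounded there by the maximum principle. It remains to find $s>0$, independent of $x'$, such that $a_j(0)\le s^2$ for at most $mn$ fields. For the other fields, $|a_j|\approx1$ on a smaller disc of uniform size.

Suppose that $a_j(0)\le s^2$. As $a_j\ge0$ on the real axis, $|a_j'(0)|\lesssim s$. Hence $a_j(t)\lesssim|t+is|^2$. Put $d=m-j+1$ and
\[
\Phi(w)=\frac{s_m(w)}{s_{j-1}(w)\,O_j(w)^d\,(w+is)^{2d}}.
\]
On the real axis $|s_m/s_{j-1}|\lesssim|R_j|^d$ by Lemma~\ref{ratio}. So $|\Phi|\lesssim1$ on the diameter of $\Delta_{r/2}^+$, while $|\Phi|\lesssim(\im w)^{-C}$ on its circular arc. Both bounds are uniform in $s$. Moreover $\Phi$ is the quotient of a bounded function by an outer function, so $\log|\Phi|$ is majorized by the Poisson integral of its boundary values. It follows that $|\Phi|\lesssim1$ on $\Delta_{r/4}^+$. Now $s_{j-1}/s_m$ is the elementary symmetric function of degree $d$ in the $1/g_i$. With \eqref{outer} this gives $\min_i|g_i(w_s)|\lesssim s^{2-\vartheta}$, and therefore
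\[
|G_i\cdot V(F_i)|\lesssim s^{2-\vartheta}\quad\text{at }w_s,\text{ for some }i.
\]
If this happens for more than $mn$ fields, then $n+1$ of them share the same $i$. Their differences are constant vectors that span $\C^n$. So $|G_i(w_s)|\lesssim s^{2-\vartheta}$. Since $\vartheta<1$, this contradicts \eqref{triv} when $s$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{hopf}}
Let $|\re w|\le\im w=y$, with $y$ small. By Lemma~\ref{fact}, $|R_j(w)|\gtrsim y^\vartheta$ for all $j$. The elementary symmetric function of degree $d$ in the $1/g_i$ is $(R_{m-d+1}\cdots R_m)^{-1}=O(y^{-d\vartheta})$. Hence $|g_i(w)|\gtrsim y^\vartheta$ for every $i$. Now $g_i$ differs from the value of $V(\rho'\circ f)$ at $F_i(w)$ by $O(y^{1-\beta})$, and $1-\beta>\vartheta$. Since $v(F_i(w))\approx y$, we get $|\nabla v|\gtrsim v^\vartheta$ at all the points $F_i(w)$.

The points $\ell(w)$ cover a segment of fixed length on the inner normal at $x'$. By continuity the restriction on $x'$ can be dropped. So the inequality holds over a neighbourhood of $E'$, and by Lemma~\ref{EE} it holds near $E$.

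Finally, follow the curve of steepest descent of $v$ from a point $p$ close to $E$. Along it $v^{1-\vartheta}$ decreases at a rate bounded below. The curve therefore stays near $E$ and tends to $\pa D$ within length $O(v(p)^{1-\vartheta})$. \qed

\medskip

\no Proposition~\ref{hopf} and Lemma~\ref{der} give $|\nabla^4f|\lesssim\de^{-1/8}$ near $E$. Off $E$ the mapping extends holomorphically. By the Hardy--Littlewood lemma,
\begin{equation}\label{C3}
f\in C^{7/2}(\ov D).
\end{equation}

\section{Proof of Theorem \ref{crit} -- smoothness}

\subsection{Transversality}
By \eqref{C3} we have $\pa(\rho'\circ f)=h\,\pa\rho$ on $\pa D$, where $h\ge0$ is continuous. For complex tangent vectors $L$,
\begin{equation}\label{levi}
\cL'(df\,L,df\,L)=h\,\cL(L,L).
\end{equation}
The following is a sector argument in the manner of Baouendi--Treves \cite{BT}.

\begin{lem}\label{trans}
We have $h>0$ on $E$.
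\end{lem}

\begin{proof}
Suppose that $h(x)=0$. By Lemma~\ref{EE} it is enough to show that $f(x)\notin E'$. We may assume that $f(x)=0$ and $\rho'=-2\re z_n'+O(|z'|^2)$. Let $e=(0,\dots,0,1)$, and let $\nu$ be the inner normal at $x$. On the sector $\Pi=\{|w|\le r,\ |\arg w|\le5\pi/12\}\cup\{0\}$, the disc $\psi(w)=f(x+w\nu)$ satisfies $\psi=O(|w|)$ and $\psi_n=O(|w|^2)$.

We choose small positive numbers $T,r,\la,s$ in this order. For $z'\in D'$ with $|z'|\le s^2$ put
\[
\tilde\psi(w)=\psi(w)+\la(s^{3/2}-w^{3/2})e+z'-\psi(s),
\]
so that $\tilde\psi(s)=z'$. On the straight sides of $\Pi$ we have $\re(-w^{3/2})\ge|w|^{3/2}/3$. With $A=\la(s^{3/2}+|w|^{3/2})$, we get there
\[
\rho'(\tilde\psi)-\rho'(\psi)\le-\tfrac23A+CrA+Cs(|w|+s)\le-\tfrac12A,
\]
because $s(|w|+s)\lesssim s^{1/2}A/\la$. On the circular side, $\tilde\psi$ is close to $\psi$. So $\tilde\psi(\pa\Pi)$ lies in a compact set $K'\subset D'$ that does not depend on $z'$.

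Moreover $\tilde\psi(\pa\Pi)+te\subset D'$ for $0\le t\le T$, and $\tilde\psi(\Pi)+Te\subset D'$. For $g\in\cO(D')$, integrate $g(\tilde\psi+te)$ against the harmonic measure of $\Pi$ at $s$. The result is analytic in $t\in[0,T]$ and equals $g(z'+te)$ near $t=T$. It therefore equals $g(z')$ at $t=0$. Thus $z'\in\widehat{K'}$, and $0\notin E'$.
\end{proof}

\subsection{An estimate for the top derivatives}
Suppose that
\[
\gamma=\sup\{s:f\in C^s(\ov D)\}
\]
is finite. By \eqref{C3}, $\gamma\ge7/2$. Put $\ep=1/10$. Fix a noninteger $s\in(\gamma-\ep,\gamma)$ and an integer $K>2\gamma+3$. For $p$ near $\pa D$ let
\[
\Omega(p)=|\nabla^{K-1}f(p)|+\de(p)|\nabla^Kf(p)|+\de(p)^{\gamma-K+5/4}.
\]

\begin{lem}\label{flux}
Let $x$ be the boundary point nearest to $p$, and let $X\in\C^n$ be any partial derivative of $f$ of order $K$ at $p$. For unit complex tangent vectors $L$ at $x$,
\[
|\pa\rho'(f(x))\cdot X|+|\cL'_{f(x)}(X,df_xL)|\lesssim\Omega(p).
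\]
\end{lem}

\begin{proof}
Let $e$ be a unit vector with $|\pa\rho(p)\cdot e|\ge|\pa\rho(p)|/2$. The line $p+\C e$ is uniformly transversal to $\pa D$ near $p$. So there is a conformal map $\ell$ of a fixed half disc into $\ov D\cap(p+\C e)$ that takes the diameter into $\pa D$, with uniformly bounded derivatives, $|\ell'|\approx1$, and $\ell(iy)=p$ for some $y\approx\de(p)$.

Extend $L$ to a smooth complex tangent field. On the diameter we have the two identities $\rho'\circ f=0$ and $\ov L(\rho'\circ f)=0$. Each has the form $\Phi(t,f\circ\ell,\ov{df\circ\ell})=0$ with $\Phi$ smooth. Subtracting from $f\circ\ell$ and $df\circ\ell$ their Taylor polynomials at $0$ leaves holomorphic remainders $R=O(|w|^s)$ and $R_1=O(|w|^{s-1})$. Expanding $\Phi$ about these polynomials gives
\[
\Phi_0(t)+A(t)R(t)+B(t)\ov{R(t)}+B_1(t)\ov{R_1(t)}=O(|t|^{2s-2}).
\]
Here $\Phi_0$ is smooth, and $A,B,B_1$ may be taken to be polynomials, all with uniform bounds. The linear form $A(0)$ is $\pa\rho'$ for the first identity and $\cL'(\,\cdot\,,df\,L)$ for the second, evaluated over $\ell(0)$.

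Integrate this equation against $(t-iy)^{-K-1}$ over a fixed interval about $0$. The term $\Phi_0$ contributes $O(1)$, by integration by parts. So do the conjugated terms, since they extend holomorphically to the lower half disc. Cauchy's formula then gives
\[
|(AR)^{(K)}(iy)|\lesssim y^{2s-2-K}\lesssim y^{\gamma-K+5/4}.
\]
The derivatives of $R$ at $iy$, and of $f$ at $p$, of order at most $K-2$ are $O(y^{s-K+2})$. The Leibniz and chain rules now give $|A(0)\,\pa_e^Kf(p)|\lesssim\Omega(p)$. Replacing $\ell(0)$ by $x$ changes $A(0)$ by $O(\de(p))$. Since $\pa_e^Kf(p)$ is a homogeneous polynomial in $e$, the bound passes to its coefficients.
\end{proof}

\subsection{The maximum principle}
The weight $e^{N|z|^2}$ below plays the same role as Kohn's weight \cite{Ko}. Put $d=-\rho$ and $\omega_\tau(d)=d^{K-\gamma+\ep}(d+\tau)^{-2\ep}$. For a large $N$ consider
\[
\Psi_\tau=|\nabla^Kf|\ \omega_\tau(d)\,e^{N|z|^2},\qquad\tau>0,
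\]
with the Euclidean norm on $\nabla^Kf$. Since $|\nabla^Kf|\lesssim d^{s-K}$, this function tends to zero at $\pa D$. It attains its maximum at some $p=p_\tau\in D$.

The maximum increases to $\infty$ as $\tau\to0$. Otherwise $|\nabla^Kf|\lesssim d^{\gamma+\ep-K}$, which contradicts the definition of $\gamma$. Hence $p_\tau$ approaches $E$, and for small $\tau$
\begin{equation}\label{large}
|\nabla^Kf(p)|\ge\de(p)^{\gamma-K+\ep}.
\end{equation}
From now on $\de=\de(p)$, the implied constants do not depend on $N$, and $\tau$ is small in terms of $N$.

Let $x$ be the boundary point nearest to $p$, and $\nu$ the inner normal there. Maximality gives
\[
|\nabla^Kf(p+t\nu)|\lesssim e^{CNt}\Big(\frac\de{\de+t}\Big)^3|\nabla^Kf(p)|
\]
for $t$ in a fixed interval $[0,t_0]$. Integrating in $t$ and using \eqref{large}, we get
\begin{equation}\label{Om}
\Omega(p)\lesssim\de\,|\nabla^Kf(p)|.
\end{equation}

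Let $L$ be a unit vector with $\pa\rho(p)\cdot L=0$. The complex Hessian of $\log\Psi_\tau$ at $p$ is nonpositive, and $\log|\nabla^Kf|$ is plurisubharmonic. Hence
\[
N\le(\log\omega_\tau)'(d)\,\cL_p(L,L),\qquad\text{where}\quad0<(\log\omega_\tau)'(d)\le K/d.
\]
Moving from $p$ to $x$ changes the Levi form by $O(\de)$. By Lemma~\ref{trans}, $h(x)\gtrsim1$. So for large $N$, \eqref{levi} gives
\[
\cL'(df_xL,df_xL)\gtrsim N\de\,|L|^2
\]
on the complex tangent space at $x$. In particular $df_x$ maps this space onto the complex tangent space at $f(x)$.

Let $X$ be a derivative of order $K$ at $p$ with $|X|\approx|\nabla^Kf(p)|$. Write $X=df_xL+X^\perp$ with $X^\perp$ complex normal. By Lemma~\ref{flux} and \eqref{Om}, $|X^\perp|\lesssim\de|X|$. Hence $|X|\lesssim|L|$, and
\[
N\de\,|L|^2\lesssim\cL'(X-X^\perp,df_xL)\lesssim\de\,|X||L|\lesssim\de\,|L|^2.
\]
This is false for large $N$. Therefore $f\in C^\infty(\ov D)$.

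\subsection{The inverse of a biholomorphism}
Let $f$ be biholomorphic, with inverse $F$. We show that $df$ is invertible at each $x\in\pa D$. If $x\notin E$, then $f$ and $F$ extend holomorphically across $x$ and $f(x)$ by Lemma~\ref{EE}, and the claim is clear.

Let $x\in E$ and $p=x+t\nu$. Since $h(x)>0$, we have $\de'(f(p))\approx t$. Cauchy's estimates on tangential discs of radius comparable to $\sqrt t$ give $|dF|\lesssim t^{-1/2}$ on $\ker\pa\rho'(f(p))$. The vector $df_p\nu$ is bounded and uniformly transversal to this kernel, and $dF$ maps it to $\nu$. So $|(df_p)^{-1}|\lesssim t^{-1/2}$. A unit vector in $\ker df_x$ would have an image of size $O(t)$ under $df_p$, so there is no such vector. Thus $f:\ov D\to\ov{D'}$ is a local diffeomorphism. As it is bijective between the interiors, it is a diffeomorphism. This proves Theorem~\ref{crit}. \qed

\section{Proof of Theorem \ref{main}}

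\no Let $\cU$ be the interior, in the $C^1$ topology, of the set of domains that satisfy the hypothesis of Theorem~\ref{crit} for some $\theta$. We must show that $\cU$ contains the domains in (i) and (ii), and that it is dense. Let $W(D)$ be the compact set of boundary points where the Levi form is positive semidefinite.

\begin{lem}\label{open}
If $V$ and $S$ are defined and satisfy \eqref{hyp} on $W(D_0)$, then $D_0\in\cU$.
\end{lem}

\begin{proof}
The inequalities \eqref{hyp} are open conditions on $(x,\pa\rho(x))$. So it suffices to show that $E(D)$ lies in a given neighbourhood of $W(D_0)$ when $D$ is $C^1$ close to $D_0$.

At $x\in\pa D_0\sm W(D_0)$ the Levi form has a negative eigenvalue. Hence there are an inner normal vector $e$ and a small closed analytic disc $\psi$ with $\psi(0)=x$, such that $\psi+e$ lies in $D_0$ and the boundary of $\psi+te$ lies in $D_0$ for $0\le t\le1$. We take $e$ so short that $\rho$ has negative derivative along the segment from $x$ to $x+e$. For $D$ close to $D_0$ and $z\in D$ close to $x$, the discs $\psi+z-x+te$ have the same properties with respect to $D$, and their centres $z+te$ lie in $D$. Continuing the mean value formula in $t$, as in Lemma~\ref{trans}, we find that all such $z$ lie in a single hull. So $E(D)$ misses a fixed neighbourhood of $x$. A finite covering finishes the proof.
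\end{proof}

\subsection{Case (i)}
Let $D$ be strictly star-shaped about the origin. This means that $V=\sum z_j\pa/\pa z_j$ satisfies $\re V\rho>0$ on $\pa D$. The first inequality in \eqref{hyp} then holds for some $\theta<\pi/2$.

By Webster's theorem \cite{We}, nondegeneracy of the Levi form implies that $\{(x,[\pa\rho(x)]):x\in\pa D\}$ is totally real in $\C^n\times\mathbb P^{n-1}$. Hence the compact manifold
\[
\Lambda=\{(x,e^{it}\pa\rho(x)):x\in\pa D,\ t\in\mathbb R\}
\]
is totally real in $\C^{2n}$. Continuous functions on such a manifold are uniform limits of functions holomorphic near it \cite{RS}. Let $S_0$ approximate the function $e^{it}$ on $\Lambda$, and put
\[
S(z,\z)=\frac1{2\pi}\int_0^{2\pi}e^{-it}S_0(z,e^{it}\z)\,dt.
\]
Then $S$ is homogeneous of degree one and extends to a conic neighbourhood of $\Lambda$. Also $S(x,\pa\rho(x))$ is as close to $1$ as we wish. By Lemma~\ref{open}, $D\in\cU$.

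\subsection{Case (ii)}
Take $\eta_n=\eta(n,\pi/4)$, which is less than $\pi/4$, and apply Lemma~\ref{open} with $S=V(z)\cdot\z$.

\subsection{Density}
Let $D=\{\rho<0\}$ be arbitrary. We cut shallow grooves in $\pa D$ that separate $W$ into small pieces. Choose two bases of complex linear forms on $\C^n$ such that no two of the $2n$ forms are proportional. Let $x_1,\dots,x_{4n}$ be their real and imaginary parts. Choose small numbers $r$, then $\ep\ll r$, then $\tau$, and put
\[
\tilde\rho=\rho-\ep\sum_{j=1}^{4n}\big(\sin^2(x_j/r)+\tau^2\big)^{1/2},\qquad\tilde D=\{\tilde\rho<0\}.
\]
Then $\|\tilde\rho-\rho\|_{C^1}=O(\ep/r)$, uniformly in $\tau$. On a wall $\{x_j\in\pi r\mathbb Z\}$, the Levi form satisfies
\[
\tilde\cL(L,L)\le C_r|L|^2-\frac{\ep\,|\pa x_j(L)|^2}{r^2\tau}.
\]

Each point of $\pa\tilde D$ has a neighbourhood of fixed size on which the direction $[\pa\tilde\rho]$ stays uniformly away from all the forms in one of the two bases. For small $\tau$, the Levi form has a negative eigenvalue on all the walls belonging to that basis in this neighbourhood. These walls cut $\C^n$ into cells of diameter $O(r)$. So every point of $W(\tilde D)$ lies in a relatively open and closed subset of diameter $O(r)$. It follows that $W(\tilde D)$ is a finite disjoint union of compact sets $K_i$ of diameter $O(r)$.

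Near $K_i$, let $V$ be the constant field $\ov{\pa\tilde\rho(p_i)}$ for some $p_i\in K_i$. Then $|\arg V\tilde\rho|=O(r+\ep/r)$ on $W(\tilde D)$, and $\tilde D\in\cU$ by case (ii). Since $r$ and $\ep/r$ can be arbitrarily small, $\cU$ is dense. \qed

\end{document}
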